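\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notrem}[theorem]{Notation and Remark}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title[Central simple modules of a general linear form]
{Central simple modules of a general linear form and the Lefschetz
properties of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the Harima--Watanabe criterion for the Strong Lefschetz
Property. For a standard graded Artinian Gorenstein algebra $A$ in
characteristic zero and a general linear form $g$, our results are these.
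\begin{itemize}
\item[1.] $A$ has the Strong Lefschetz Property as soon as the central simple
modules of $(A,g)$ have the \emph{Weak} Lefschetz Property. An equivalent
condition is that no two Jordan blocks of $g$ differ in size by one.
\item[2.] If the central simple modules of some $(A,z)$ have Lefschetz elements
with matrix coefficients, then so does $A$, and $\dim A/g^kA$ lies between the
$k$-th and the $2k$-th entries of the Sperner vector.
\item[3.] Every Artinian complete intersection has such an element.
\end{itemize}
For every complete intersection we also prove that multiplication by $g$ is
injective in a range of degrees which grows linearly with the codimension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $A=\bigoplus_{i=0}^cA_i$ is a standard graded Artinian algebra with
$A_c\ne0$ over an infinite field $K$, and
\[
\operatorname{char}K=0\quad\text{or}\quad\operatorname{char}K>c .
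\]
We write $\m$ for the maximal ideal and put $h_i=\dim A_i$. One says that $A$,
or a graded $A$-module, has the \emph{Weak Lefschetz Property} (WLP) if some
linear form acts with maximal rank between any two consecutive degrees. The
\emph{Strong Lefschetz Property} (SLP) asks for a linear form $g$ for which all
the maps $\times g^{c-2i}:A_i\to A_{c-i}$, $i\le c/2$, are bijective. We call
$g\in A_1$ \emph{general} if, for each $k$, the rank of $\times g^k:A\to A$ is
the largest attained by a linear form. General forms make up a non-empty
Zariski open subset of $A_1$.

The \emph{central simple modules} of a pair $(A,z)$, $z\in A_1$, are the
non-zero modules among
\[
U(f)=\frac{(0:z^f)+(z)}{(0:z^{f-1})+(z)},\qquad f\ge1 .
\]
Harima and Watanabe introduced them as a tool for proving the SLP of complete
intersections. It is a long-standing conjecture that all complete intersections
have the SLP in characteristic zero (see \cite{RRR}), and even the WLP is open.
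The earlier results closest to ours are the following, in characteristic zero.

\begin{itemize}
\item[(1)] A Gorenstein algebra has the SLP exactly when, for some $z$, its
central simple modules all have the SLP (\cite{HW1}, Theorem 1.2).
\item[(2)] The Gorenstein hypothesis in (1) can be traded for a condition on
reflecting degrees, and the grading need not be standard (\cite{HW2},
Theorem 5.2). Central simple modules also give a lower bound for the rank of a
general linear form (\cite{HW3}).
\item[(3)] Complete intersections of codimension three (\cite{HMNW}) and
complete intersections of at most five quadrics (\cite{AR}) have the WLP.
\item[(4)] For a complete intersection of $n\ge5$ forms of degree $d$, the map
$\times g:A_i\to A_{i+1}$ is injective if $i+1\le(3d-1)/2$ (\cite{BMMN}). This
range does not grow with $n$.
\end{itemize}

Our first theorem adds two conditions to (1), neither of which requires the SLP
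of any module.

\begin{theorem}\label{th1}
Let $A$ be Gorenstein and let $g$ be a general linear form. Then $\m$
annihilates every central simple module of $(A,g)$, and these four conditions
are equivalent.
\begin{itemize}
\item[(i)] $A$ has the SLP.
\item[(ii)] For some $z\in A_1$, every central simple module of $(A,z)$ has the
SLP.
\item[(iii)] Every central simple module of $(A,g)$ has the WLP.
\item[(iv)] No two Jordan blocks of $\times g$ differ in size by exactly one.
\end{itemize}
If they fail, and $i$ is least such that $\times g^{c-2i}:A_i\to A_{c-i}$ is not
bijective, then $c-2i$ is the largest block size congruent to $c$ modulo $2$.
\end{theorem}

Next we weaken the hypothesis in (ii), for an arbitrary $z$. We say that a graded
module $U$ has the \emph{SLP of order $N$} if some $N\times N$ matrix of linear
forms acts on $U^N$ as a strong Lefschetz element would
(Definition~\ref{def}). Order one is the usual SLP. Following \cite{HW1}, put
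\[
\SP_k(A)=\sum_{i=0}^c\max\{h_i-h_{i-k},\,0\}\qquad(k\ge1).
\]
When the Hilbert function is symmetric and unimodal, the SLP amounts to
$\dim A/g^kA=\SP_k(A)$ for all $k$. Our main theorem is the following.

\begin{theorem}\label{th2}
Let $A$ be Gorenstein and let $N\ge1$. Suppose that, for some $z\in A_1$, every
central simple module of $(A,z)$ has the SLP of order $N$. Then $A$ has the SLP
of order $N$, and a general linear form $g$ satisfies
\begin{equation}\label{eq:main}
\SP_k(A)\ \le\ \dim A/g^kA\ \le\ \SP_{2k}(A)\qquad\text{for all }k\ge1 .
\end{equation}
\end{theorem}

For $N=1$ the first assertion is the substantial half of (1). For larger $N$ the
hypothesis is strictly weaker, and $2k$ cannot be replaced by $2k-1$
(Example~\ref{ex:cubic}). The gain is that the weaker property can be verified
for \emph{all} complete intersections.

\begin{theorem}\label{th3}
Let $A=K[x_1,\dots,x_n]/(F_1,\dots,F_n)$ be any Artinian complete intersection,
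with $d_j=\deg F_j\ge2$, and let $g$ be a general linear form.
\begin{itemize}
\item[(1)] $A$ has the SLP of some order $N$, and \eqref{eq:main} holds. In
particular $\dim A/gA\le2\max_ih_i$.
\item[(2)] For $0\le i\le c$ and $k\ge1$,
\[
\dim\,(0:g^k)_i\ \le\ h_i\,\frac{h_i+\dots+h_{i+k-1}}{h_i+\dots+h_c}.
\]
In particular $\times g:A_i\to A_{i+1}$ is injective for
$i\le\frac1{10}\log_2(d_1\cdots d_n)$, and hence for $i\le n/10$.
\item[(3)] If $\operatorname{char}K=0$ and $0\le i\le c$, then
$\times g^k:A_i\to A_{i+k}$ is injective whenever
\[
h_i+\dots+h_{i+k-1}<\min\Big\{\prod_j(d_j-a_j)\ \Big|\
a_j\in\{0,\dots,d_j-1\},\ \sum_ja_j=i\Big\}.
\]
For quadrics, $\times g:A_i\to A_{i+1}$ is thus injective for $i\le2n/9$.
\end{itemize}
\end{theorem}

Part (3) uses the Eisenbud--Green--Harris theorem from the recent preprints
\cite{O1,O2}. No other proof in this paper depends on them. For fixed $d$ and
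large $n$, parts (2) and (3) reach a positive proportion of the conjectured range
$i<c/2$. For fixed $n$ and large $d$ the range of \cite{BMMN} remains better.

In Section~6 we show that $\times g:A_2\to A_3$ is injective for all complete
intersections of $n\ge6$ quadrics. This gives the WLP for six quadrics. It also
settles the cubic case of Beauville's problem on the variation of hyperplane
sections, which was left open in \cite{BMMN}. We do not prove the full
conjecture, which would replace $2k$ by $k$ in \eqref{eq:main} for complete
intersections.

The proofs rest on Proposition~\ref{key}, obtained by differentiating $g^f$ with
respect to $g$. This device is classical. It underlies the Grauert--M\"ulich
theorem and the Socle Lemma \cite{HU}, and related arguments occur in
\cite{BFP} and, for commuting nilpotent matrices, in \cite{FPS}. The factor two
in \eqref{eq:main} is modelled on the comparison of commutative and
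non-commutative rank in \cite{FR}. Comparing a complete intersection with a
monomial one through commuting linear forms with non-commuting coefficients is
the method of \cite{O1,O2}, where the coefficients lie in a division algebra.
Matrix coefficients suffice for us, and they come from the classical
linearization of forms (\cite{Ch}, \cite{HUB}).

\section{Some basic facts on Jordan bases}

A degree one endomorphism $L$ of a finite dimensional graded vector space $V$
has a homogeneous Jordan basis. Such a basis is a union of \emph{strings}
$v,Lv,\dots,L^{f-1}v$ with $L^fv=0$. A string has \emph{type} $[a,b]$ if its first
and last vectors have degrees $a$ and $b$. The number of strings of each type
does not depend on the basis.

\begin{definition}\label{def}
We call $L$ a \emph{Lefschetz operator with centre $s/2$} if
$L^{s-2i}:V_i\to V_{s-i}$ is bijective for all integers $i\le s/2$. Equivalently,
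$a+b=s$ for every string. A finite graded $A$-module $U$ has the \emph{SLP of
order $N$} if some $N\times N$ matrix $T$ with entries in $A_1$ is a Lefschetz
operator on $U^N$.
\end{definition}

The centre is the centre of symmetry of the Hilbert function, and the condition
on $T$ is Zariski open. The types of the strings of a Lefschetz operator are
nested intervals, so all its powers have maximal rank in each degree.

We need two known facts on monomial complete intersections.

\begin{lemma}\label{monomial}
Let $B=K[t_1,\dots,t_n]/(t_1^{d_1},\dots,t_n^{d_n})$ and $s=\sum(d_j-1)$.
\begin{itemize}
\item[(1)] If $\operatorname{char}K$ is zero or greater than $s$, then
$t_1+\dots+t_n$ is a Lefschetz operator on $B$
{\rm(\cite{St}, \cite{Wa}, \cite{Co})}.
\item[(2)] If $J\subset B$ is a monomial ideal, then $\dim J_i/\dim B_i$ is
non-decreasing for $0\le i\le s$. This is the normalized matching property of a
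product of chains {\rm(\cite{An}, Chapter 4)}.
\end{itemize}
\end{lemma}

\begin{notrem}\label{notation}
Let $z\in A_1$, and fix a homogeneous Jordan basis of $A$ for $\times z$. For a
basis vector $e$ in a string of type $[a,b]$, put
\[
\alpha(e)=\deg e-a,\qquad\beta(e)=b-\deg e,\qquad w(e)=\alpha(e)-\beta(e).
\]
We call $w(e)$ the \emph{weight} of $e$. A string of length $f$ has the weights
$1-f,3-f,\dots,f-1$, and $z$ raises weights by two.

The ideal $(z^k)$ is spanned by the basis vectors with $\alpha\ge k$, and the ideal
$(0:z^k)$ by those with $\beta<k$. Hence the first vectors of the strings of length
$f$ give a basis of $U(f)$. Moreover, for $y\in A_1$, every basis vector $e'$
occurring in $ye$ satisfies
\begin{equation}\label{eq:order}
\alpha(e')\ge\alpha(e),\qquad\beta(e')\le\beta(e).
\end{equation}
Thus $\times y=y^{(0)}+y^{(1)}+\cdots$, where $y^{(r)}$ raises weights by exactly
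$r$, and $y^{(0)}$ collects the terms for which both inequalities in
\eqref{eq:order} are equalities.

Sending $z^jv$ to $\bar v\otimes t^j$, for $v$ the first vector of a string, gives
an isomorphism of graded vector spaces
\begin{equation}\label{eq:split}
A\cong\bigoplus_fU(f)\otimes K[t]/(t^f),\qquad
z\leftrightarrow1\otimes t,\quad y^{(0)}\leftrightarrow y\otimes1 .
\end{equation}
The assertion on $y^{(0)}$ holds on first vectors by the definition of $U(f)$. It
extends to all vectors because $y^{(0)}$ commutes with $z$, as one sees from the
part of weight two in $yz=zy$.
\end{notrem}

The next lemma is a form of \cite{HW1}, Proposition 4.6.

\begin{lemma}\label{duality}
If $A$ is Gorenstein, then $\times z$ has as many strings of type $[a,b]$ as of
type $[c-b,c-a]$. In particular the Hilbert function of $U(f)$ is symmetric about
$(c-f+1)/2$.
\end{lemma}

\begin{proof}
We have $A\cong\operatorname{Hom}_K(A,K)(-c)$ as graded $K[z]$-modules. This
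shifted dual turns a string of type $[a,b]$ into one of type $[c-b,c-a]$.
\end{proof}

\section{The central simple modules of a general linear form}

In this section $A$ need not be Gorenstein. We fix a general linear form $g$ and
use Notation~\ref{notation} with $z=g$.

\begin{proposition}\label{key}
We have $\m\,U(f)=0$ for every $f$.
\end{proposition}

\begin{proof}
If $f>c$, then $U(f)$ is concentrated in degree zero and the claim is clear.
Let $f\le c$, so that $f\neq0$ in $K$, and let $y\in A_1$.

Let $r$ be the rank of $\times g^f$. Choose bases of the source and the target in
which this map has the matrix
$\left(\begin{smallmatrix}I_r&0\\0&0\end{smallmatrix}\right)$. Since $g$ is general
and $K$ is infinite, the $(r+1)$-minors of multiplication by
\[
(g+\lambda y)^f=g^f+\lambda fg^{f-1}y+\cdots
\]
vanish identically in $\lambda$. Take a minor obtained by bordering $I_r$ with one
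row and one column. Its coefficient of $\lambda$ is the corresponding entry in the
lower right block of $\times fg^{f-1}y$. That block is therefore zero, which means
\[
g^{f-1}y\,(0:g^f)\subset(g^f).
\]
So if $v\in(0:g^f)$, then $g^{f-1}(yv-gu)=0$ for some $u\in A$. Hence
$yv\in(0:g^{f-1})+(g)$. As $A_1$ generates $\m$, the proposition follows.
\end{proof}

For a basis vector $e$ in a string of type $[a,b]$, put
\[
\mu(e)=\deg e-w(e)=a+b-\deg e .
\]
This is the degree of the mirror image of $e$ in its string.

\begin{corollary}\label{raise}
Let $y\in A_1$, and let $e'$ be a basis vector occurring in $ye$. Then
$w(e')\ge w(e)+1$ and $\mu(e')\le\mu(e)$. In particular, for each $s$, the basis
vectors with $\mu\le s$ span an ideal of $A$.
\end{corollary}

\begin{proof}
Proposition~\ref{key} and \eqref{eq:split} give $y^{(0)}=0$, which is the first
inequality. The second follows because $\deg e'=\deg e+1$.
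\end{proof}

We draw two numerical consequences.

\begin{proposition}\label{factor2}
Let $T$ be any $N\times N$ matrix with entries in $A_1$. Then
\[
N\dim A/g^kA\le\dim A^N/T^{2k}A^N\qquad(k\ge1).
\]
Consequently \eqref{eq:main} holds if $A$ has the SLP of some order.
\end{proposition}

\begin{proof}
Let $W_j\subset A$ be the span of the basis vectors of weight at least $j$. By
Corollary~\ref{raise}, $T^{2k}$ maps $(W_{-k})^N$ into $(W_k)^N$. Hence
\[
\dim A^N/T^{2k}A^N=\dim\ker T^{2k}\ge N\cdot\#\{e\mid-k\le w(e)\le k-1\}.
\]
A string of length $f$ has exactly $\min\{f,k\}$ weights in this interval, and it
contributes the same number to $\dim A/g^kA$. This proves the inequality.

If $T$ is a Lefschetz operator, then $T^{2k}$ has maximal rank in each degree, so
its cokernel has dimension $N\SP_{2k}(A)$. This gives the upper bound in
\eqref{eq:main}. The lower bound holds because
$\dim(A/g^kA)_i\ge\max\{h_i-h_{i-k},0\}$.
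\end{proof}

\begin{proposition}\label{kernel}
Let $J$ be the ideal of $A$ generated by $(0:g^k)_i$. Then
\[
\dim_KJ\le h_i+h_{i+1}+\dots+h_{i+k-1}.
\]
\end{proposition}

\begin{proof}
Let $V$ be the span of the basis vectors $e$ such that
\[
\deg e\ge i,\qquad\beta(e)\le k-1,\qquad\mu(e)\le i+k-1 .
\]
By \eqref{eq:order} and Corollary~\ref{raise}, $V$ is an ideal. The space
$(0:g^k)_i$ is spanned by the basis vectors of degree $i$ with $\beta\le k-1$. For
these $\mu=i-\alpha+\beta\le i+k-1$. Hence $J\subset V$.

The vectors of a string of type $[a,b]$ are indexed by $\beta=0,\dots,b-a$. They have
degree $b-\beta$, and $\mu=a+\beta$. Those lying in $V$ are therefore given by
\begin{align*}
0\le\beta&\le\min\{b-a,\ b-i,\ k-1,\ i+k-1-a\}\\
&=\min\{b,\ i+k-1\}-\max\{a,\ i\}.
\end{align*}
Their number is the number of integers in $[a,b]\cap[i,i+k-1]$. Summing over all
strings gives $\dim V=h_i+\dots+h_{i+k-1}$.
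\end{proof}

\section{Proofs of Main Theorem~\ref{th2} and Theorem~\ref{th1}}

\begin{proof}[Proof of Theorem~\ref{th2}]
We use Notation~\ref{notation} for the given $z$. Finitely many non-empty open
subsets of an affine space over $K$ have a common point. So one $N\times N$ matrix
$T$ of linear forms is a Lefschetz operator on every non-zero $U(f)^N$. By
Lemma~\ref{duality} its centre there is $(c-f+1)/2$. On $A^N$, write
$T=T^{(0)}+T^{(1)}+\cdots$ according to weight.
\smallskip

\noindent\emph{Step 1}: $z+T^{(0)}$ is a Lefschetz operator on $A^N$.

By \eqref{eq:split}, it is the direct sum of the operators $T\otimes1+1\otimes t$
on $U(f)^N\otimes K[t]/(t^f)$. Decompose $U(f)^N$ into strings for $T$. A string of
type $[a,b]$ has $a+b=c-f+1$. It contributes a shifted copy of
$K[s,t]/(s^{b-a+1},t^f)$ on which the operator is $s+t$. This copy occupies the
degrees from $a$ to $b+f-1=c-a$. Since $c-2a\le c$, Lemma~\ref{monomial}~(1) shows
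that $s+t$ is a Lefschetz operator on it, with centre $c/2$.
\smallskip

\noindent\emph{Step 2}: For $\lambda\in K\setminus\{0\}$, let $D_\lambda$ be the
degree preserving automorphism of the vector space $A^N$ which multiplies vectors
of weight $w$ by $\lambda^w$. Then
\[
D_\lambda\,(\lambda^{-2}z+T)\,D_\lambda^{-1}
=z+T^{(0)}+\lambda T^{(1)}+\lambda^2T^{(2)}+\cdots .
\]
The right side is polynomial in $\lambda$, and it is a Lefschetz operator at
$\lambda=0$. So it is one for all but finitely many $\lambda$. For such a
$\lambda\ne0$, the matrix $\lambda^{-2}zI_N+T$ is a Lefschetz operator on $A^N$. Thus
$A$ has the SLP of order $N$, and \eqref{eq:main} follows from
Proposition~\ref{factor2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The first assertion is Proposition~\ref{key}, and (ii)$\Rightarrow$(i) is
Theorem~\ref{th2} with $N=1$. If (i) holds, then $g$ is a strong Lefschetz element,
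so its strings have types $[a,c-a]$. Their lengths all have the same parity, and
each $U(f)$ lies in a single degree. This gives (ii), (iii) and (iv).

Now suppose that (i) fails, and let $i<c/2$ be least such that
$\times g^{c-2i}:A_i\to A_{c-i}$ is not bijective. We show that (iii) and (iv) fail.
\smallskip

\noindent\emph{Step 1}: For $j<i$, a string of $\times g$ meets degree $j$ if and
only if it meets degree $c-j$. Suppose a string of type $[a,b]$ has $a<i$. Taking
$j=a$ gives $b\ge c-a$, and then taking $j=c-b$ gives $a\le c-b$. So $a+b=c$. In the
same way $b>c-i$ implies $a+b=c$. Therefore
\begin{equation}\label{eq:ends}
a\ge i\iff b\le c-i .
\end{equation}

\noindent\emph{Step 2}: The first vectors of the strings form a basis of
$\bar A=A/(g)$, and a first vector has $\mu=b$. By Corollary~\ref{raise}, the first
vectors of the strings with $b\le s$ span an ideal $G_s$ of $\bar A$. By
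\eqref{eq:ends}, $G_{c-i}=\bar A_{\ge i}$, and this ideal is generated in degree $i$.
Hence the module
\[
Q=G_{c-i}/G_{c-i-1}
\]
is generated in degree $i$. The dimension of $Q_a$ is the number of strings of type
$[a,c-i]$.
\smallskip

\noindent\emph{Step 3}: Since $h_i=h_{c-i}$, the map $\times g^{c-2i}$ is not onto
$A_{c-i}$. So some string meets degree $c-i$ and starts in a degree $a>i$. By
\eqref{eq:ends} it ends in degree $c-i$. Thus $Q_a\ne0$, and Step~2 gives $Q_i\ne0$
and $Q_{i+1}\ne0$. With Lemma~\ref{duality} we obtain strings of each of the types
\[
[i,\,c-i],\qquad[i+1,\,c-i],\qquad[i,\,c-i-1].
\]
The first two have lengths $c-2i+1$ and $c-2i$, so (iv) fails. The last two show
that $U(c-2i)$ is non-zero in degrees $i$ and $i+1$. This module is annihilated by
$\m$, so it does not have the WLP, and (iii) fails.

Finally, a string of length greater than $c-2i+1$ has $a<i$ or $b>c-i$. By Step~1
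its length is congruent to $c+1$ modulo $2$. This proves the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{th3}}

Let $R=K[x_1,\dots,x_n]$ and $A=R/(F_1,\dots,F_n)$, so that $c=\sum(d_j-1)$. The
theorem is clear for $n=1$. We assume $n\ge2$. Then $d_j\le c$, so each $d_j$ is
non-zero in $K$. Put $P=K[t_1,\dots,t_n]$ and $B=P/(t_1^{d_1},\dots,t_n^{d_n})$.

The first lemma is known (\cite{Ch}; see also \cite{HUB}). We recall its short
proof.

\begin{lemma}\label{root}
Let $K$ be algebraically closed, and let $F\in R$ be a non-zero form of degree
$d\ge2$, with $d\ne0$ in $K$. Then $L^d=F\cdot I$ for some square matrix $L$ of linear
forms.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $d$-th root of unity. For a product
$G=\ell_1\cdots\ell_d$ of linear forms, define $d\times d$ matrices by
$Me_j=\ell_je_{j+1}$ and $De_j=\zeta^je_j$, with indices modulo $d$. Then
$M^d=G\cdot I$, $D^d=I$ and $DM=\zeta MD$.

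Suppose that $L^d=F\cdot I$, and put $X=L\otimes D$ and $Y=I\otimes M$. Then
$XY=\zeta YX$. The Gaussian binomial coefficients $\binom dj_\zeta$ vanish for
$0<j<d$, so
\[
(X+Y)^d=X^d+Y^d=(F+G)\cdot I .
\]
The lemma follows by induction on the number of terms of $F$.
\end{proof}

\begin{proposition}\label{transfer}
Let $K$ be algebraically closed. For some $N$ there are commuting $N\times N$
matrices $T_1,\dots,T_n$ of linear forms such that $A^N\cong B^N$ as graded
$P$-modules, where $t_j$ acts on $A^N$ by $T_j$.
\end{proposition}

\begin{proof}
Choose $L_j$ with $L_j^{d_j}=F_j\cdot I$ by Lemma~\ref{root}, and put
\[
T_j=I\otimes\dots\otimes L_j\otimes\dots\otimes I,
\]
with $L_j$ in the $j$-th place. These matrices commute. If $N$ is their size, they
make $E=R^N$ a graded $P$-module on which $t_j^{d_j}$ acts as $F_j$. The quotient
\[
E/(t_1^{d_1},\dots,t_n^{d_n})E=A^N
\]
is finite dimensional, so $E$ is finitely generated over $P$ by the graded Nakayama
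lemma. The sequence $t_1^{d_1},\dots,t_n^{d_n}$ is $E$-regular, because
$F_1,\dots,F_n$ is $R$-regular. By the Auslander--Buchsbaum formula, $E$ is free over
$P$. Its Hilbert series is $N/(1-q)^n$, so a homogeneous basis consists of $N$
elements of degree zero. Thus $E\cong P^N$ and $A^N\cong B^N$.
\end{proof}

\begin{corollary}\label{matching}
For every homogeneous ideal $J\subset A$, the ratio $\dim J_i/h_i$ is non-decreasing
for $0\le i\le c$.
\end{corollary}

\begin{proof}
We may assume that $K$ is algebraically closed. The subspace
$J^{\oplus N}\subset A^N$ is stable under the $T_j$. By Proposition~\ref{transfer} it
corresponds to a graded submodule of $B^N$. Take an initial submodule of its preimage
in $P^N$. This yields monomial ideals $J^{(1)},\dots,J^{(N)}$ of $B$ with
$N\dim J_i=\sum_\nu\dim J^{(\nu)}_i$ for all $i$. Now apply
Lemma~\ref{monomial}~(2) to each of them.
\end{proof}

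\begin{proof}[Proof of Theorem~\ref{th3}]
(1) Over the algebraic closure of $K$, the matrix $T_1+\dots+T_n$ is a Lefschetz
operator by Proposition~\ref{transfer} and Lemma~\ref{monomial}~(1). The Lefschetz
condition on a matrix of linear forms is the non-vanishing of a polynomial defined
over $K$. Since $K$ is infinite, such a matrix exists over $K$. Now
\eqref{eq:main} follows from Proposition~\ref{factor2}. For the last claim, note that
$\SP_2(A)\le2\SP_1(A)=2\max_ih_i$, the Hilbert function being unimodal.
\smallskip

(2) Let $J$ be the ideal generated by $Z=(0:g^k)_i$. Corollary~\ref{matching} and
Proposition~\ref{kernel} give
\[
\frac{\dim Z}{h_i}\,(h_i+\dots+h_c)\ \le\ \dim J\ \le\ h_i+\dots+h_{i+k-1},
\]
which is the stated bound.

Now let $k=1$, and put $\delta=\dim A=d_1\cdots d_n\ge2^n$ and $H_i=h_0+\dots+h_i$.
Evaluating the Hilbert series at $1/8$ gives $H_i\le8^i(8/7)^n$. Since
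$(64/49)^5<4$, for $i\le\frac1{10}\log_2\delta$ we get
\[
h_i^2+H_{i-1}\ \le\ H_i^2\ \le\ 64^i\,(64/49)^n\ <\ \delta^{3/5}\delta^{2/5}=\delta .
\]
Hence $h_i^2<h_i+\dots+h_c$, and $\dim Z<1$.
\smallskip

(3) We use the Eisenbud--Green--Harris theorem in the following form (\cite{O1};
\cite{O2}, Corollary 1.2). In characteristic zero, a homogeneous ideal of $R$ which
contains a regular sequence of degrees $d_1,\dots,d_n\ge2$ has the Hilbert function of
a monomial ideal which contains $x_1^{d_1},\dots,x_n^{d_n}$.

Thus $J$ has the Hilbert function of a monomial ideal of $B$. If $Z\ne0$, that ideal
contains a non-zero monomial $t_1^{a_1}\cdots t_n^{a_n}$ of degree $i$, so
$\dim J\ge\prod(d_j-a_j)$. Under the stated inequality this contradicts
Proposition~\ref{kernel}.

For quadrics and $k=1$ the inequality reads $\binom ni<2^{n-i}$. We have
$\binom ni(2/7)^i\le(9/7)^n$. So for $i\le2n/9$,
\[
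2^i\binom ni\le(9/7)^n\,7^{2n/9}=(9^9/7^7)^{n/9}<2^n ,
\]
because $9^9/7^7<471<2^9$.
\end{proof}

\section{Some applications and examples}

In degree two, Proposition~\ref{kernel} can be combined with Macaulay's growth
theorem instead.

\begin{proposition}\label{quadrics}
Let $A$ be an Artinian complete intersection of $n\ge6$ quadrics, and let $g$ be
general. Then $\times g:A_2\to A_3$ is injective. For $n=6$, the algebra $A$ has the
WLP.
\end{proposition}

\begin{proof}
Suppose that $gu=0$ with $0\ne u\in A_2$. The algebra $C=A/(0:u)$ is Gorenstein of
socle degree $s=n-2$. By Proposition~\ref{kernel},
\begin{equation}\label{eq:small}
\dim C=\dim uA\le\binom n2 .
\end{equation}
Put $m=\dim C_1$. Then $C$ is a quotient of a polynomial ring in $m$ variables, in
which the images of the $F_j$ generate an Artinian ideal. So $C$ is a quotient of an
Artinian complete intersection $C'$ of $m$ quadrics, and $m\ge s$.

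If $m=s$, the socle of $C'$ survives in $C$. Then $C=C'$ has dimension
$2^{n-2}>\binom n2$, against \eqref{eq:small}.

If $m\ge s+1$, then $\dim C_{s-1}=m\ge s+1$. By Macaulay's theorem,
$\dim C_j\le j+1$ implies $\dim C_{j+1}\le j+2$ for $j\ge1$. Hence $\dim C_j\ge j+2$
for $1\le j\le s-1$, and
\[
\dim C\ge2+(s+1)+\sum_{j=2}^{s-1}(j+2)=\binom n2+n-5 .
\]
This again contradicts \eqref{eq:small}.

So $(0:g)_2=0$. Since $A$ has no socle below degree $n$, the ideal $(0:g)$ also
vanishes in degrees $0$ and $1$. For $n=6$, duality gives surjectivity in the remaining
degrees.
\end{proof}

The hyperplane sections of a smooth hypersurface have \emph{maximal variation} if the
map sending a smooth section to its isomorphism class is generically finite.

\begin{corollary}
The hyperplane sections of every smooth complex cubic hypersurface in $\mathbb P^r$,
$r\ge5$, have maximal variation.
\end{corollary}

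\begin{proof}
By Beauville's criterion, stated in \cite{BMMN}, Section 1, the assertion is equivalent
to the injectivity of $\times g:A_2\to A_3$ on the Jacobian ring $A$. This ring is a
complete intersection of $r+1\ge6$ quadrics, so Proposition~\ref{quadrics} applies.
\end{proof}

Cubic threefolds are covered by \cite{AR}, and hypersurfaces of degree at least four by
\cite{BMMN}. We close with two examples which mark the limits of Theorems~\ref{th1}
and~\ref{th2}.

\begin{example}
The bound on the characteristic in Theorem~\ref{th1} is sharp. Let
$\operatorname{char}K=p$ and $A=K[x,y]/(x^2,y^p)$, so that $c=p$. Every linear form has
$p$-th power zero, so (i) fails. For general $g$ we have $A=K[x,g]/(x^2,g^p)$. There are
two Jordan blocks, both of size $p$, and the only central simple module is
$K[x]/(x^2)$. Thus (ii), (iii) and (iv) hold.
\end{example}

\begin{example}\label{ex:cubic}
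Let $A$ be the Gorenstein algebra with Macaulay dual generator
\[
G=\sum_{i,j=1}^2X_{ij}U_iV_j ,
\]
a known cubic with vanishing Hessian (see \cite{GR}). Its Hilbert function is
$(1,8,8,1)$. Then $A$ has the SLP of order two, but not the WLP.
\end{example}

\begin{proof}
Identify $A_2$ with the dual of $A_1$. An $N\times N$ matrix $T$ of linear forms acts
from $A_1^N$ to $A_2^N$ by the Hessian matrix of $G$, with $N\times N$ matrices over $K$
substituted for the variables. Let $P_i$ and $Q_j$ be the matrices substituted for $U_i$
and $V_j$. The result has the form
$\left(\begin{smallmatrix}0&\Phi\\\Phi'&*\end{smallmatrix}\right)$ with square blocks,
where
\[
\Phi(a_1,a_2,b_1,b_2)=(Q_ja_i+P_ib_j)_{i,j},
\]
and $\Phi'$ is the transpose of the same map formed with the transposes of $P_i,Q_j$.

For $N=1$, the map $\Phi$ kills $(P_1,P_2,-Q_1,-Q_2)$. So it is always singular, and the
WLP fails. For $N=2$, take $P_1=Q_1=I$. Eliminating $a_2,b_1,b_2$ identifies $\ker\Phi$
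with $\ker(Q_2P_2-P_2Q_2)$. Hence $\Phi$ and $\Phi'$ are invertible when $P_2,Q_2$ are the
matrix units $E_{12},E_{21}$. Also $T^3:A_0^2\to A_3^2$ is bijective for $T=gI$ with
$g^3\ne0$. Both conditions are open, so some $T$ satisfies both.
\end{proof}

This algebra satisfies the hypothesis of Theorem~\ref{th2} with $z=0$ and $N=2$, while
$\dim A/gA>\SP_1(A)$. So a proof of the full conjecture must use more about complete
intersections than Gorenstein duality and the SLP of some order.

\end{document}
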